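\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\DeclareMathOperator{\ord}{ord}

\title{Plurigenera and simultaneous canonical modifications of a $\mu$-constant family of hypersurface singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a family of isolated hypersurface singularities with constant Milnor number has constant plurigenera and admits a simultaneous canonical modification, in every dimension. This settles the canonical-model form of Teissier's problem on simultaneous resolution. The main step shows that every jet through the singular point of one fibre deforms to the nearby fibres. We obtain the deformed jet by solving a Floer-type equation on a disc and stretching a neck. An elementary example marks the limit of this rigidity: the \L{}ojasiewicz exponent need not be constant, which disproves a conjecture of Teissier.
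\end{abstract}

\section{Introduction}
Let $\Delta\subset\C$ be a disc and let $F(x,t)=f_t(x)$ be holomorphic near $\{0\}\times\Delta\subset\C^n\times\Delta$, with $n\ge2$ and $f_t(0)=0$. We assume throughout that the family is \emph{$\mu$-constant}: each $f_t$ has an isolated critical point at the origin, whose Milnor number does not depend on $t$. Write $X_t=\{f_t=0\}$ and $\cX=\{F=0\}$. We ask how much of the birational geometry of $X_t$ is controlled by this one integer.

In \cite{Tei80}, B.~Teissier raised the problem of resolving such a family simultaneously. For surfaces, a simultaneous resolution exists after a finite base change as soon as the canonical modifications of the fibres form a flat family. H.~Laufer \cite{Lau83} proved that they do when the topological type is constant, and the recent preprint \cite{OAI26} shows that $\mu$-constant families of surfaces are topologically trivial.

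In higher dimensions there is no preferred resolution. The canonical modification is still unique, and its behaviour in families is governed by the plurigenera \cite{Ish91}. The first plurigenus is constant by A.~Varchenko's theorem on the spectrum \cite{Var82}, and Newton non-degenerate families admit a simultaneous embedded resolution \cite{LMS22}. To our knowledge, the constancy of the higher plurigenera and the existence of a simultaneous canonical modification were open for general families with $n\ge4$.

We recall the definitions. For $n\geq3$, an isolated hypersurface singularity $(X,0)\subset(\C^n,0)$ is normal, and its canonical sheaf is generated by the Poincar\'e residue $\omega$. A prime divisor $E$ over $X$ has log discrepancy $a(E)=1+\ord_E\omega$. For $k\ge1$ and $c\in\{1,k\}$, set
\[
I_{k,c}(X)=\{g\in\cO_{X,0}\mid \ord_Eg\ge c-k\,a(E)\text{ for all $E$ with centre }0\}.
\]
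It suffices to test the exceptional divisors of one log resolution. The plurigenera of Kn\"oller and of Watanabe \cite{Kno73,Wat80} are
\[
\gamma_k(X)=\dim\cO_{X,0}/I_{k,k}(X),\qquad \delta_k(X)=\dim\cO_{X,0}/I_{k,1}(X).
\]
The canonical modification is $X^{\rm can}=\operatorname{Proj}\bigl(\cO_X\oplus\bigoplus_{k\ge1}I_{k,k}(X)\bigr)$.

Our results are as follows.

\begin{theorem}\label{thm:main}
Let $f_t$ be a $\mu$-constant family in $n\ge3$ variables.
\begin{enumerate}
\item For every $k\geq 1$, the plurigenera $\gamma_k(X_t)$ and $\delta_k(X_t)$ do not depend on $t$.
\item The canonical modification $\cX^{\rm can}$ of the total space is flat over $\Delta$, and its fibre over every $t$ is $X_t^{\rm can}$.
\end{enumerate}
\end{theorem}

\begin{rem}
No base change is needed. The proof does not use \cite{OAI26}, so for $n=3$ it gives another route to simultaneous resolution after base change. For $n\geq4$ we do not construct a simultaneous resolution with smooth fibres.
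\end{rem}

The theorem rests on a statement about jets, which has content even when the $X_t$ are already canonical. For $m\ge1$, let $P^m$ be the space of $\C^n$-valued polynomials in $z$ of degree less than $m$, and put
\[
Y^m(f)=\{\xi\in P^m\mid \xi(0)=0,\ f(\xi(z))\equiv0 \bmod z^m\}.
\]

\begin{theorem}\label{thm:jets}
Let $f_t$ be a $\mu$-constant family, $t_0\in\Delta$ and $\xi\in Y^m(f_{t_0})$. Then the distance from $\xi$ to $Y^m(f_t)$ tends to $0$ as $t\to t_0$. In particular, no irreducible component of the analytic set $\cY^m=\{(\xi,t)\mid\xi\in Y^m(f_t)\}$ lies in a fibre over $\Delta$.
\end{theorem}

Flatness of the reduced jet spaces was obtained by M.~Leyton-\'Alvarez \cite{Ley18} assuming a simultaneous embedded resolution.

A deformed jet may have lower order at the origin than the original one, and this can affect metric invariants. The \L{}ojasiewicz exponent $\mathcal L(f)$ is the least $\alpha$ such that $|\nabla f(x)|\ge c|x|^\alpha$ near $0$ for some $c>0$. The conjecture that it is constant in $\mu$-constant families goes back to Teissier \cite{Tei77}. It is proved in \cite{BKO21} for non-degenerate families of surfaces.

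\begin{theorem}\label{thm:loj}
For small $t$, the family
\[
f_t(x,y,w)=(w^2-y^3)^2+y^3(xy-tw)^2+x^8(x^2-t^2y)^2+y^7
\]
is $\mu$-constant. It has $\mathcal L(f_0)=11$, and $\mathcal L(f_t)\ge12$ for $t\ne0$.
\end{theorem}

Theorem \ref{thm:jets} also gives a short proof of a known result, due to J.~Fern\'andez de Bobadilla and T.~Pe\l{}ka \cite{FP24}.

\begin{cor}
A $\mu$-constant family is equimultiple.
\end{cor}

Indeed, let $m$ be the multiplicity of $f_{t_0}$. Then $Y^m(f_{t_0})$ is the whole linear space $L=\{\xi(0)=0\}$. Since $L\times\{t_0\}$ is not a component of $\cY^m$, we have $\cY^m=L\times\Delta$. Thus every $f_t$ has multiplicity at least $m$, and $t_0$ was arbitrary.

\medskip
The plan for Theorem \ref{thm:jets} resembles that of R.~Pedrotti's work on the fixed point Floer cohomology of Dehn twists \cite{Ped22}: stretch a neck, confine the solutions of a Floer equation so that a finite-dimensional count applies at each stage, and only then pass to the limit. We use none of the results of that paper. Our neck lies in the domain, and confinement comes from a $C^0$ estimate rather than from an energy bound.

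The domain is a disc. The parameter of the family equals $t_0$ near its centre and near its boundary, and equals $t$ on a long neck in between. We perturb the Cauchy--Riemann equation so that $F$ stays holomorphic along solutions. The order of contact imposed at the centre is therefore still visible on the neck. A degree argument gives a solution for every sufficiently long neck, and in the limit the neck becomes an arc for $f_t$.

Imposing jet conditions on Floer discs is an idea of M.~McLean \cite{McL20}, proposed in connection with the conjecture of \cite{BFLN22}. Combining Floer continuation with the L\^e--Ramanujam cobordism comes from \cite{FP24}. The passage from jets to discrepancies, recalled in the appendix, is due to L.~Ein, M.~Musta\c t\u a and T.~Yasuda \cite{EMY03}. The proof of Theorem \ref{thm:loj} is independent of the rest.

\tableofcontents

\section{Setting up the perturbed Cauchy--Riemann equation}
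Until the end of Section \ref{sec:jets} we fix $m$, take $t_0=0$, and write $P=P^m$ and $Y_t=Y^m(f_t)$. We give $P$ the supremum norm on the closed unit disc. For a map $u$ holomorphic near $0$, we denote by $j(u)\in P$ its Taylor polynomial of degree less than $m$.

Adding $y_1^{m+1}+y_2^{m+1}$ to $F$, in two new variables, keeps the family $\mu$-constant and multiplies every $Y_t$ by the same vector space. We may therefore assume that $n\ge4$.

\subsection{Two vector fields adapted to the family}
Let $\nabla$ be the holomorphic gradient in $x$, let the dot denote the complex bilinear pairing, and let $B_r\subset\C^n$ be the closed ball of radius $r$. A \emph{Milnor radius} for $f_t$ is a number $\rho$ such that $X_t$ is transverse to $\partial B_r$ for all $0<r\le\rho$. We use two classical facts about $\mu$-constant families.

\begin{itemize}
\item[(LS)] \cite{LS73} Near the axis $\{0\}\times\Delta$, the gradient $\nabla F$ vanishes only on the axis. Moreover $|\partial_tF|/|\nabla F|\to0$ as $(x,t)$ tends to any point of the axis.
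\item[(LR)] \cite{LR76} Let $n\ge4$ and let $\rho$ be a small Milnor radius for $f_0$. For all sufficiently small $t$ and every Milnor radius $\rho'<\rho$ for $f_t$, the cobordism $X_t\cap\{\rho'\le|x|\le\rho\}$ is diffeomorphic to a product.
\end{itemize}

By (LS), the vector field $W=-\partial_tF\,\overline{\nabla F}/|\nabla F|^2$ extends continuously by zero over the axis. It satisfies
\begin{equation}\label{eq:W}
\nabla F\cdot W+\partial_tF=0.
\end{equation}
Choose $R>0$ so that, on $B_R\times\{|t|\le R\}$, the gradient vanishes only on the axis and $|F|,|\nabla F|,|W|\le1$. Extend $W$ to all $x\in\C^n$ by composing with the radial retraction onto $B_R$.

Since $W$ need not be Lipschitz, moving along it can carry the centre of a jet away from the origin. A second vector field will bring the centre back.

\begin{lemma}\label{lem:Z}
Let $\rho<R$ and $t$ be as in \textup{(LR)}, and let $\varepsilon>0$. There is a smooth vector field $Z$ on $\C^n$, compactly supported in $\{0<|x|<\rho\}$, such that $\nabla f_t\cdot Z=0$ and whose flow $\varphi^\tau$ satisfies $\varphi^1(X_t\cap B_{\rho/2})\subset B_\varepsilon$.
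\end{lemma}
\begin{proof}
By (LR) and the conic structure inside a Milnor ball of $f_t$, the manifold $X_t\cap\{0<|x|<\rho\}$ is diffeomorphic to $N\times\R$. Here $N$ is compact and the end $-\infty$ corresponds to the origin. A suitable compactly supported vector field in the $\R$-direction has the required time-one flow. It is a section of the vector bundle $\ker df_t$ over a closed submanifold of $\{0<|x|<\rho\}$. Extend it to a compactly supported section of that bundle.
\end{proof}

\subsection{Stretching the neck of the disc}
Write $z=e^{s+i\theta}$ on the punctured unit disc, and let $\nu\ge3$ be the stretching parameter. Let $\chi(s)$ be the continuous function which equals $1$ on $[-3\nu,-2]$, vanishes outside $[-3\nu-1,-1]$, and is affine on the two remaining unit intervals. Let $\beta(s)$ equal $1/\nu$ on $[-2\nu,-\nu]$ and $0$ elsewhere.

We switch the perturbation on in two stages, along the arc
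\[
\Lambda=([0,1]\times\{0\})\cup(\{1\}\times[0,1]).
\]
For $\lambda=(\lambda_1,\lambda_2)\in\Lambda$, put $\sigma(s)=\lambda_1t\chi(s)$. Our equation, for a map $u$ from the disc to $\C^n$, is
\begin{equation}\label{eq:floer}
\partial_su+i\partial_\theta u=g_\lambda(u):=\sigma'(s)\,W(u,\sigma(s))+\lambda_2\,\beta(s)\,Z(u).
\end{equation}

We use it in integral form. For a bounded measurable $g$ supported in $\{-3\nu-1\le s\le-1\}$, let
\[
Tg(z)=\frac1{2\pi}\iint g(\zeta)\,\frac{\zeta}{z-\zeta}\,ds'\,d\theta',\qquad \zeta=e^{s'+i\theta'}.
\]
This is the Cauchy transform of $g/(2\bar z)$. Hence $Tg$ lies in $W^{1,q}_{\rm loc}$ for all $q<\infty$, solves $(\partial_s+i\partial_\theta)Tg=g$, and is holomorphic off the support of $g$. For fixed $\nu$, the operator $T$ is compact from $L^\infty$ to $C^0$.

We denote by $\widehat u(s)$ the mean of a map $u$ over the circle $|z|=e^s$.

\begin{lemma}\label{lem:cauchy}
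There is a constant $C_0\ge1$, independent of $\nu$, with the following property. If $p\in P$ and $u=p+Tg$, then
\begin{equation}\label{eq:mean}
\widehat u(s)=u(0)+\int_{-\infty}^s\widehat g(s')\,ds',\qquad \widehat u(s)=p(0)\ \text{ for }s\ge-1,
\end{equation}
and
\begin{equation}\label{eq:osc}
\bigl|u(z)-\widehat u(s)-\bigl(p(z)-p(0)\bigr)\bigr|\le C_0\sup_{s',\theta'}e^{-|s-s'|/2}\,|g(\zeta)|.
\end{equation}
\end{lemma}
\begin{proof}
The mean over $\theta$ of the kernel $\zeta/(z-\zeta)$ is $-1$ for $s<s'$ and $0$ for $s>s'$. Thus $\widehat u(s)=p(0)-\int_s^0\widehat g$, which gives \eqref{eq:mean}. After subtracting this mean, the kernel depends only on $z/\zeta$, has a simple pole at $z=\zeta$, and is $O(e^{-|s-s'|})$ for $|s-s'|\geq1$. Its product with $e^{|s-s'|/2}$ is therefore integrable on the cylinder, and \eqref{eq:osc} follows.
\end{proof}

\subsection{A transverse slice and the choice of constants}\label{sec:const}
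The jets satisfying the conclusion of Theorem \ref{thm:jets} form a closed set. It is therefore enough to treat a smooth point $\xi_0$ of the reduced variety $Y_0$. Let $Y$ be the irreducible component of $Y_0$ through $\xi_0$. Rescaling $z$ preserves every $Y_t$, so we may assume $\|\xi_0\|<R/2$.

We now make the following choices, in this order.
\begin{enumerate}
\item A closed ball $S$ centred at $\xi_0$, in a complex affine subspace of $P$ complementary to $T_{\xi_0}Y$. We take it so small that $S\cap Y_0=\{\xi_0\}$ and $\|p\|\le R/2$ on $S$. Let $\Theta(p)$ be the maximum of $|p(0)|$ and the moduli of the Taylor coefficients of $f_0\circ p$ of degree less than $m$. Then $\eta:=\min_{\partial S}\Theta>0$.
\item A small Milnor radius $\rho$ for $f_0$, with $5\rho<\min(\eta,R/2)$.
\item A parameter $t\ne0$ with $|t|\le\rho/(2C_0)$, small enough for (LR) to apply.
\item A number $\varepsilon>0$ and a vector field $Z$ as in Lemma \ref{lem:Z}.
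\end{enumerate}

\begin{defi}
A \emph{solution} is a triple $(\lambda,p,u)$, with $\lambda\in\Lambda$, $p\in S$ and $u$ a continuous map from the closed unit disc to $\C^n$, such that
\[
u=p+Tg_\lambda(u),\qquad j(u)\in Y.
\]
\end{defi}

Such a $u$ solves \eqref{eq:floer}, is holomorphic for $s<-3\nu-1$, and has $u(0)=0$. Its jet at the origin may be very far from $\xi_0$. Only $p$ is required to be close to $\xi_0$.

\section{Uniform bounds on solutions with a long neck}
Below, $o(1)$ denotes a quantity which tends to zero as $\nu\to\infty$, uniformly over all solutions, with the choices of Section \ref{sec:const} fixed.

\begin{theorem}\label{thm:confine}
Every solution $(\lambda,p,u)$ satisfies
\begin{enumerate}
\item[\textup{(a)}] $|\widehat u(-2\nu)|\le|t|$, and $u-\widehat u=o(1)$ on $\{-2\nu\le s\le-\nu\}$, and
\[
\widehat u(-\nu)=\varphi^{\lambda_2}\bigl(\widehat u(-2\nu)\bigr)+o(1).
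\]
\end{enumerate}
If $\nu$ is large enough, every solution also satisfies:
\begin{enumerate}
\item[\textup{(b)}] $|u-p|\le5\rho$ on the whole disc;
\item[\textup{(c)}] the function $h=F(u,\sigma)$ is holomorphic on the disc, and $|h(z)|\le|z|^m$;
\item[\textup{(d)}] $p\notin\partial S$.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) The term $g=g_\lambda(u)$ is bounded by $|t|$ for $s$ in $[-3\nu-1,-3\nu]$ or $[-2,-1]$. It is bounded by $\sup|Z|/\nu$ for $s\in[-2\nu,-\nu]$, and it vanishes elsewhere. Since $u(0)=0$, \eqref{eq:mean} gives $|\widehat u(s)|\le|t|$ for $s\le-2\nu$.

For $s\in[-2\nu,-\nu]$ the right side of \eqref{eq:osc} is $o(1)$, because both unit intervals are at distance at least $\nu-2$. By the Schwarz lemma, $|p(z)-p(0)|\le Re^{s}$. Hence $u-\widehat u=o(1)$ there.

In the variable $\tau=(s+2\nu)/\nu\in[0,1]$, \eqref{eq:mean} now reads
\[
\frac{d\widehat u}{d\tau}=\lambda_2\,\widehat{Z(u)}=\lambda_2\,Z(\widehat u)+o(1).
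\]
As $Z$ is Lipschitz, Gronwall's inequality yields
\begin{equation}\label{eq:ode}
\widehat u(s)=\varphi^{\lambda_2\tau}\bigl(\widehat u(-2\nu)\bigr)+o(1),\qquad -2\nu\le s\le-\nu.
\end{equation}

(b) The flow preserves $B_\rho$, and $|t|\le\rho/2$. So \eqref{eq:ode} gives $|\widehat u|\le\rho+o(1)$ for $s\le-\nu$. After that, $\widehat u$ changes by at most $|t|$. For large $\nu$ we conclude that
\begin{equation}\label{eq:centre}
|\widehat u(s)|\le2\rho\ \text{ for all }s,\qquad\text{and in particular }|p(0)|\le2\rho.
\end{equation}
For large $\nu$ we also have $|g|\le|t|$. By \eqref{eq:osc}, $|u-p|\le4\rho+C_0|t|\le5\rho$.

(c) By (b), $u$ takes values in $B_R$. Since $F$ is holomorphic, the chain rule and \eqref{eq:floer} give, almost everywhere,
\[
(\partial_s+i\partial_\theta)h=\sigma'\,(\nabla F\cdot W+\partial_tF)(u,\sigma)+\lambda_2\beta\,\nabla F(u,\sigma)\cdot Z(u).
\]
The first term vanishes by \eqref{eq:W}. Wherever $\lambda_2\beta\ne0$ we have $\lambda_1=1$ and $\sigma=t$, so the second term vanishes by Lemma \ref{lem:Z}. Thus $h$ is holomorphic by Weyl's lemma.

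Near the origin $h=f_0\circ u$, which vanishes to order at least $m$ because $j(u)\in Y_0$. Since $|h|\le1$, the Schwarz lemma gives $|h|\le|z|^m$.

(d) On the unit circle $\sigma=0$, so $|h-f_0\circ p|\le|u-p|\le5\rho$ there. By (c) and the Cauchy estimates, the Taylor coefficients of $f_0\circ p$ of degree less than $m$ have modulus at most $5\rho$. Together with \eqref{eq:centre}, this gives $\Theta(p)\le5\rho<\eta$.
\end{proof}

\section{Proof of Theorem \ref{thm:jets}}\label{sec:jets}
\begin{prop}\label{prop:exist}
For every sufficiently large $\nu$ there is a solution with $\lambda=(1,1)$.
\end{prop}
\begin{proof}
Fix $\nu$ for which Theorem \ref{thm:confine}(d) holds. Let $\mathcal B$ be the Banach space of continuous maps from the closed disc to $\C^n$ which are holomorphic for $|z|<e^{-3\nu-1}$. The jet map $j:\mathcal B\to P$ is bounded. The map
\[
K:\Lambda\times S\times\mathcal B\to\mathcal B,\qquad K_\lambda(p,v)=Tg_\lambda(p+v),
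\]
is continuous, and $K_{(0,0)}=0$. Its image is relatively compact, because $W$ and $Z$ are bounded.

Let $q:\widetilde Y\to Y$ be a proper resolution which is an isomorphism over the smooth locus. Define
\[
\Psi_\lambda:\widetilde Y\times S\times\mathcal B\to P\times\mathcal B,\qquad
\Psi_\lambda(y,p,v)=\bigl(p+j(v)-q(y),\ v-K_\lambda(p,v)\bigr).
\]
Every zero of $\Psi_\lambda$ gives a solution $(\lambda,p,p+v)$.

Suppose that there is no solution with $\lambda=(1,1)$. Then $\Psi$ has no zero with $(\lambda,p)$ in the compact set
\[
A=(\Lambda\times\partial S)\cup(\{(1,1)\}\times S).
\]
In fact $\|\Psi\|\ge\kappa$ over $A$, for some $\kappa>0$. To see this, take a sequence along which $\Psi\to0$. After passing to a subsequence, $(\lambda,p)$ converges, $v$ converges by the compactness of $K$, and $y$ converges by the properness of $q$. The limit would be a zero.

By Schauder's approximation lemma there is a bounded continuous map $K'$, with values in a finite-dimensional complex subspace $\mathcal B'\subset\mathcal B$, such that $\sup\|K'-K\|<\kappa/2$. Replacing $K'_\lambda$ by $K'_\lambda-K'_{(0,0)}$, we arrange that $K'_{(0,0)}=0$ and $\sup\|K'-K\|<\kappa$. Using $K'$ in place of $K$ gives a homotopy
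\[
\Psi'_\lambda:\widetilde Y\times S\times\mathcal B'\to P\times\mathcal B'
\]
between oriented manifolds of the same dimension. Its zero set is compact, and it has no zero over $A$. The Brouwer degree of $\Psi'_\lambda$ over $0$ is therefore defined and independent of $\lambda$. It vanishes at $\lambda=(1,1)$.

At $\lambda=(0,0)$, a zero has $v=0$ and $p=q(y)\in S\cap Y=\{\xi_0\}$. There is exactly one such zero, and it is nondegenerate because $S$ is transverse to $Y$. The degree is $1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:jets}]
For large $\nu$, let $u_\nu$ be a solution given by Proposition \ref{prop:exist}. On the annulus $e^{-\nu}<|z|<e^{-2}$ it is holomorphic and $\sigma=t$. By Theorem \ref{thm:confine}(b), a subsequence converges locally uniformly on $0<|z|<e^{-2}$ to a bounded holomorphic map $u$, which extends over the origin. By parts (b) and (c),
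\begin{equation}\label{eq:limit}
|u-\xi_0|\le5\rho+\operatorname{diam}S,\qquad |f_t(u(z))|\le|z|^m\qquad\text{for }|z|<e^{-2}.
\end{equation}

We next locate $u(0)$. Passing to a further subsequence, $\widehat u_\nu(-2\nu)$ converges to a point $x_*\in B_{\rho/2}$. By parts (a) and (c),
\[
f_t(x_*)=\lim f_t\bigl(u_\nu(e^{-2\nu})\bigr)=0.
\]
The mean $\widehat u_\nu$ is constant on $[-\nu,-2]$. Hence part (a) and Lemma \ref{lem:Z} give
\[
u(0)=\lim\widehat u_\nu(-\nu)=\varphi^1(x_*)\in B_\varepsilon.
\]

The bounds \eqref{eq:limit} do not depend on $\varepsilon$. Letting $\varepsilon\to0$ and applying Montel's theorem, we obtain a holomorphic map $u$ satisfying \eqref{eq:limit} and $u(0)=0$. Then $j(u)\in Y_t$. By the Cauchy estimates,
\[
\|j(u)-\xi_0\|\le C_m(5\rho+\operatorname{diam}S),
\]
where $C_m$ depends only on $m$. We were free to choose $S$ and $\rho$ arbitrarily small, and then any sufficiently small $t\neq0$. This proves the theorem.
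\end{proof}

\section{Proof of Theorem \ref{thm:main}}
We return to the original family, with $n\ge3$. It is enough to argue near an arbitrary point of $\Delta$, which we take to be $0$. Fix $k\geq1$ and $c\in\{1,k\}$. The new ingredient is that the ideals $I_{k,c}$ are closed under specialization.

\begin{prop}\label{prop:closed}
Let $G(x,t)=g_t(x)$ be holomorphic near $(0,0)$. If $g_t|_{X_t}\in I_{k,c}(X_t)$ for all small $t\ne0$, then $g_0|_{X_0}\in I_{k,c}(X_0)$.
\end{prop}
\begin{proof}
We may assume $g_0|_{X_0}\neq0$. Let $E$ be a divisor over $X_0$ with centre $0$. Put $b=\ord_Eg_0$ and $e=\ord_E\nabla f_0$, choose $m>2e+b$, and let $D=(n-1)m-a(E)$.

By Lemma \ref{lem:emy}, the locus in $Y^m(f_0)$ where $\nabla f_0$ and $g_0$ have orders $e$ and $b$ has dimension at least $D$. Choose a point $\xi$ at which it has local dimension at least $D$.

Some irreducible component $\mathcal C$ of the germ of $\cY^m$ at $(\xi,0)$ then has a central fibre of dimension at least $D$. By Theorem \ref{thm:jets}, $t$ does not vanish identically on $\mathcal C$. So $\dim\mathcal C\ge D+1$. It follows that there are points $(\xi',t)$ arbitrarily close to $(\xi,0)$ with $t\ne0$ and $\dim_{\xi'}Y^m(f_t)\ge D$.

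Near $(\xi,0)$, the orders of $\nabla f_t$ and $g_t$ along a jet are at most $e$ and $b$. Hence, for some $e'\le e$ and $b'\le b$, the locus in $Y^m(f_t)$ with orders $e'$ and $b'$ has dimension at least $D$. Lemma \ref{lem:emy} provides a divisor $E'$ over $X_t$ with centre $0$, and an integer $q\ge1$, such that
\[
q\,a(E')\le a(E),\qquad q\ord_{E'}g_t=b'.
\]
Since $g_t\in I_{k,c}(X_t)$, we conclude that
\[
\ord_Eg_0=b\ge b'\ge q\bigl(c-k\,a(E')\bigr)\ge c-k\,a(E).\qedhere
\]
\end{proof}

We combine this with three known results, which hold for arbitrary deformations.

\begin{itemize}
\item[(I)] \cite{Ish86} In a one-parameter deformation of a normal isolated singularity of dimension at least two, $\delta_k$ is upper semicontinuous.
\item[(II)] \cite{Kaw99}, \cite[Chapter VI]{Nak04} Let $\pi:V\to\cX$ be a projective resolution of a normal analytic space, and let $X'\subset V$ be a smooth prime divisor which is not $\pi$-exceptional. Then $\pi_*\cO_V(k(K_V+X'))\to\pi_*\cO_{X'}(kK_{X'})$ is surjective for all $k\ge1$.
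\item[(III)] \cite{BCHM10}, and \cite{Fuj22} in the analytic category. For such a $\pi$, the $\cO_\cX$-algebra $\bigoplus_k\pi_*\cO_V(kK_V)$ is locally finitely generated. Its Proj is the canonical modification of $\cX$.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The hypersurface $\cX$ is singular only along the axis, so it is normal. Let $\Omega$ be its Poincar\'e residue. Choose a projective log resolution $\pi:V\to\cX$ which is an isomorphism off the axis, and in which the strict transform $X'$ of $X_0$ is smooth.

Call an exceptional divisor $\mathcal E$ \emph{horizontal} if it dominates $\Delta$. After shrinking $\Delta$, all other exceptional divisors lie over $t=0$, and for $t\ne0$ the fibre $V_t$ is a log resolution of $X_t$. By adjunction, the components of $\mathcal E\cap V_t$ have log discrepancy $a(\mathcal E)=1+\ord_{\mathcal E}\Omega$. Put
\[
H=\sum_{\mathcal E\text{ horizontal}}\bigl(c-k\,a(\mathcal E)\bigr)\mathcal E,\qquad \cJ=\pi_*\cO_V(-H)\subset\cO_\cX.
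\]
The quotient $\cO_\cX/\cJ$ is supported on the axis. It has no torsion over $\Delta$, since $H$ is horizontal. So it is a locally free $\cO_\Delta$-module, of some rank $r$.

For $t\ne0$, sections of $\cJ$ restrict to elements of $\pi_*\cO_{V_t}(-H)=I_{k,c}(X_t)$. Proposition \ref{prop:closed} therefore gives
\begin{equation}\label{eq:incl}
\cJ\cdot\cO_{X_0}\subset I_{k,c}(X_0).
\end{equation}

\emph{The case $c=1$.} The coherent sheaf $R^1\pi_*\cO_V(-H)$ is supported on the axis, and has no torsion over a small punctured disc. Hence $\cJ\to I_{k,1}(X_t)$ is surjective for small $t\ne0$, and $\delta_k(X_t)=r$. By \eqref{eq:incl}, $\delta_k(X_0)\le r$. The opposite inequality is (I). Thus $\delta_k$ is locally constant.

\emph{The case $c=k$.} Use $\Omega$ to identify $\cI_k=\pi_*\cO_V(kK_V)$ with an ideal of $\cO_\cX$. It does not depend on $V$, and $\cI_k\subset\cJ$.

Let $g\in I_{k,k}(X_0)$. By (II), $g\,\omega^k$ is the residue along $X'$ of a section $G\,(\Omega/t)^k$ of $\cO_V(k(K_V+X'))$. Since $t$ vanishes on $X'$, the form $G\,\Omega^k$ is holomorphic on $V$. So $G\in\cI_k$, and $G$ restricts to $\pm g$. Together with \eqref{eq:incl}, this shows that
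\[
\cI_k\cdot\cO_{X_0}=\cJ\cdot\cO_{X_0}=I_{k,k}(X_0).
\]
At the origin we thus have $\cJ\subset\cI_k+t\,\cO_\cX$. As $\cO_\cX/\cJ$ has no $t$-torsion, this means $\cJ=\cI_k+t\cJ$. Nakayama's lemma gives $\cJ=\cI_k$ there. Consequently $\cO_\cX/\cI_k$ is flat over $\Delta$ at $0$, and
\begin{equation}\label{eq:fibre}
\cI_k/t\,\cI_k=I_{k,k}(X_0).
\end{equation}
The same argument applies at every point of $\Delta$. Hence $\cO_\cX/\cI_k$ is a locally free $\cO_\Delta$-module whose fibre over $t$ has dimension $\gamma_k(X_t)$. This completes part 1.

By (III), $\cX^{\rm can}=\operatorname{Proj}\bigoplus_k\cI_k$. Each $\cI_k$ is torsion-free, hence flat, over $\Delta$, so $\cX^{\rm can}$ is flat over $\Delta$. Proj commutes with base change, so \eqref{eq:fibre}, applied at each point of $\Delta$, identifies the fibres with the $X_t^{\rm can}$. This proves part 2.
\end{proof}

\section{Proof of Theorem \ref{thm:loj}}
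Write $f_t=g_t+y^7$. The polynomial $g_t$ is homogeneous of degree $12$ for the weights $(1,2,3)$. It is singular along the curve $s\mapsto(ts,s^2,s^3)$, which is smooth for $t\ne0$ and a cusp for $t=0$. Equisingular families whose critical curve degenerates from smooth to singular appear in \cite{FdB13}. Adding a term of higher weight is the weighted L\^e--Yomdin construction of \cite{AFLM10}.

\begin{proof}[Proof of Theorem \ref{thm:loj}]
Put $A=w^2-y^3$ and $B=xy-tw$. The critical points of $g_0=A^2+x^2y^5+x^{12}$ are the solutions of
\[
wA=0,\qquad 6y^2A=5x^2y^4,\qquad x(y^5+6x^{10})=0.
\]
If $A=0$, these equations force $x=0$. If $A\ne0$, then $w=0$ and $y\ne0$. This gives $y=-5x^2/6$ and then $(5/6)^5=6$, which is false. So the critical set of $g_0$ is $\{x=A=0\}$.

Write a point near the origin as $p=(rq_1,r^2q_2,r^3q_3)$, with $|q|=1$ and $0<r<1$. Then $|p|\le r$ and $f_t(p)=r^{12}(g_t+r^2y^7)(q)$. Differentiating in $q$ gives
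\begin{equation}\label{eq:scale}
|\nabla f_t(p)|\ge r^{11}\,|\nabla(g_t+r^2y^7)(q)|.
\end{equation}
Below, $c$ denotes various positive constants. We claim that, for all small $r$ and $t$,
\begin{equation}\label{eq:r13}
|\nabla(g_t+r^2y^7)(q)|\ge c\,r^2,\qquad\text{and hence}\qquad|\nabla f_t(p)|\ge c\,r^{13}.
\end{equation}

Otherwise there is a sequence with $r\to0$, $t\to0$ and $q\to q^*$ along which the first gradient is $o(r^2)$. Then $q^*$ is a critical point of $g_0$, so $q_1^*=0$ and $q_2^*q_3^*\ne0$. Near $q^*$, the functions $(A,B,y)$ are coordinates for all small $t$. The identity
\[
y^2(x^2-t^2y)=(xy+tw)B+t^2A
\]
shows that $g_t$ is a quadratic form in $(A,B)$ with holomorphic coefficients. At $(q^*,0)$ this form is $A^2+(q_2^*)^3B^2$, which is nondegenerate. Hence, along the sequence, $g_t(q)=O(|\nabla g_t(q)|^2)=O(r^4)$. Euler's identity gives $12\,g_t(q)+14\,r^2q_2^7=o(r^2)$. This forces $q_2^*=0$, a contradiction.

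By \eqref{eq:r13}, the origin is the only critical point of $f_t$ in a fixed ball, for all small $t$. The sum of the Milnor numbers in that ball is conserved, so the family is $\mu$-constant.

Along the curve $(ts,s^2,s^3)$ we have $\nabla f_t=(0,7s^{12},0)$. For $t\ne0$ this gives $\mathcal L(f_t)\ge12$. On the $x$-axis we have $\nabla f_0=(12x^{11},0,0)$, so $\mathcal L(f_0)\ge11$.

It remains to prove that $|\nabla f_0(p)|\ge c|p|^{11}$. For small $\kappa>0$, the open set $U=\{12|q_1|^{10}+\kappa<|q_2|^5\}$ contains all critical points of $g_0$ on the unit sphere. There are three cases.
\begin{itemize}
\item If $q\notin U$, then \eqref{eq:scale} gives $|\nabla f_0(p)|\ge c\,r^{11}\ge c|p|^{11}$ for small $r$.
\item If $q\in U$ and $|x|\ge r^2$, then $|p|\le2|x|$. Hence $|\partial_xf_0|=|x|\,|2y^5+12x^{10}|\ge c|x|r^{10}\ge c|p|^{11}$.
\item If $|x|\le r^2$, then $|p|\le2r^2$. By \eqref{eq:r13}, $|\nabla f_0(p)|\ge c|p|^{13/2}\ge c|p|^{11}$.\qedhere
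\end{itemize}
\end{proof}

\begin{rem}
Adding squares of new variables changes neither $\mu$ nor $\mathcal L$, so there are such examples for every $n\ge3$. They have constant topological type, by \cite{LR76} for $n\ge4$ and by \cite{OAI26} for $n=3$. The \L{}ojasiewicz exponent is therefore not a topological invariant.
\end{rem}

\appendix
\section{Dimensions of jet spaces compute log discrepancies}
The following lemma is not new. It is a form of the computation in \cite{EMY03}, and we derive the version we need from the standard facts in \cite[\S\S4--7]{EM09}.

\begin{lemma}\label{lem:emy}
Let $X=\{f=0\}\subset(\C^n,0)$ be an isolated singularity with $n\ge3$, and let $g\in\cO_{\C^n,0}$ satisfy $g|_X\ne0$. Let $e,b\ge0$ and $m>2e+b$. Let $Q\subset Y^m(f)$ be the locus where $\nabla f$ has order $e$ and $g$ has order $b$. Then
\[
(n-1)m-\dim Q=\min q\,a(E).
\]
The minimum is over integers $q\ge1$ and divisors $E$ over $X$ with centre $0$ such that $q\ord_E\nabla f=e$ and $q\ord_Eg=b$. The set $Q$ is empty exactly when there is no such pair.
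\end{lemma}

If $g|_X=0$, then $Q$ is empty by the first step of the proof below, so this case does not occur in the proof of Proposition \ref{prop:closed}.

\begin{proof}
By finite determinacy, and by truncating $g$ at a high order, we may take $f$ and $g$ to be polynomials. Let $\mathcal A$ be the set of formal arcs on $X$ with centre $0$ along which $\nabla f$ and $g$ have orders $e$ and $b$. Let $\mathcal A_l$ be its image modulo $z^l$.

Since $m>2e$, Hensel's lemma shows that every jet in $Q$ agrees modulo $z^{m-e}$ with an arc on $X$. This arc lies in $\mathcal A$, because $m-e>\max(e,b)$. Conversely, changing an arc of $\mathcal A$ by a multiple of $z^{m-e}$ changes $f$ by a multiple of $z^m$. So $Q$ is the full preimage of $\mathcal A_{m-e}$ in $P^m$, and
\[
\dim Q=\dim\mathcal A_{m-e}+ne.
\]
For $l>\max(e,b)$, the fibres of $\mathcal A_{l+1}\to\mathcal A_l$ are affine spaces of dimension $n-1$. Thus $\operatorname{codim}\mathcal A:=(n-1)l-\dim\mathcal A_l$ does not depend on such $l$, and
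\[
(n-1)m-\dim Q=\operatorname{codim}\mathcal A-e.
\]

Take a log resolution of the maximal ideal, the Jacobian ideal and $g$, with normal crossing divisor $\bigcup E_i$. The change of variables formula gives
\[
\operatorname{codim}\mathcal A=e+\min\sum_i\alpha_i\,a(E_i),
\]
where $(\alpha_i)$ runs over the contact orders with the $E_i$ of the lifts of arcs in $\mathcal A$.

Each such $(\alpha_i)$ defines a monomial valuation $q\ord_E$ as in the statement, with $q\,a(E)=\sum\alpha_ia(E_i)$. Conversely, let $q\ord_E$ be as in the statement and put $\alpha_i=q\ord_E(E_i)$. These contact orders are realized by an arc of $\mathcal A$. Since the divisor has normal crossings, $q\,a(E)\ge\sum\alpha_ia(E_i)$. The two minima therefore agree.
\end{proof}

\begin{thebibliography}{BCHM10}
\small
\bibitem[AFLM10]{AFLM10} E. Artal Bartolo, J. Fern\'andez de Bobadilla, I. Luengo and A. Melle-Hern\'andez, \emph{Milnor number of weighted-L\^e--Yomdin singularities}, Int. Math. Res. Not. (2010).
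\bibitem[BCHM10]{BCHM10} C. Birkar, P. Cascini, C. Hacon and J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).
\bibitem[BKO21]{BKO21} S. Brzostowski, T. Krasi\'nski and G. Oleksik, \emph{The \L{}ojasiewicz exponent in non-degenerate deformations of surface singularities}, preprint (2021).
\bibitem[BFLN22]{BFLN22} N. Budur, J. Fern\'andez de Bobadilla, Q. T. L\^e and H. D. Nguyen, \emph{Cohomology of contact loci}, J. Differential Geom. 120 (2022).
\bibitem[EM09]{EM09} L. Ein and M. Musta\c t\u a, \emph{Jet schemes and singularities}, Proc. Sympos. Pure Math. 80, Part 2 (2009).
\bibitem[EMY03]{EMY03} L. Ein, M. Musta\c t\u a and T. Yasuda, \emph{Jet schemes, log discrepancies and inversion of adjunction}, Invent. Math. 153 (2003).
\bibitem[FdB13]{FdB13} J. Fern\'andez de Bobadilla, \emph{Topological equisingularity of hypersurfaces with 1-dimensional critical set}, Adv. Math. 248 (2013).
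\bibitem[FP24]{FP24} J. Fern\'andez de Bobadilla and T. Pe\l{}ka, \emph{Symplectic monodromy at radius zero and equimultiplicity of $\mu$-constant families}, Ann. of Math. 200 (2024).
\bibitem[Fuj22]{Fuj22} O. Fujino, \emph{Minimal model program for projective morphisms between complex analytic spaces}, arXiv:2201.11315.
\bibitem[Ish86]{Ish86} S. Ishii, \emph{Small deformations of normal singularities}, Math. Ann. 275 (1986).
\bibitem[Ish91]{Ish91} S. Ishii, \emph{Simultaneous canonical modifications of deformations of isolated singularities}, in Algebraic Geometry and Analytic Geometry (Tokyo, 1990), Springer (1991).
\bibitem[Kaw99]{Kaw99} Y. Kawamata, \emph{On the extension problem of pluricanonical forms}, Contemp. Math. 241 (1999).
\bibitem[Kn\"o73]{Kno73} F. W. Kn\"oller, \emph{2-dimensionale Singularit\"aten und Differentialformen}, Math. Ann. 206 (1973).
\bibitem[Lau83]{Lau83} H. Laufer, \emph{Weak simultaneous resolution for deformations of Gorenstein surface singularities}, Proc. Sympos. Pure Math. 40, Part 2 (1983).
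\bibitem[LR76]{LR76} L\^e D. T. and C. P. Ramanujam, \emph{The invariance of Milnor's number implies the invariance of the topological type}, Amer. J. Math. 98 (1976).
\bibitem[LS73]{LS73} L\^e D. T. and K. Saito, \emph{La constance du nombre de Milnor donne des bonnes stratifications}, C. R. Acad. Sci. Paris 277 (1973).
\bibitem[Ley18]{Ley18} M. Leyton-\'Alvarez, \emph{Deforming spaces of $m$-jets of hypersurfaces singularities}, J. Algebra 508 (2018).
\bibitem[LMS22]{LMS22} M. Leyton-\'Alvarez, H. Mourtada and M. Spivakovsky, \emph{Newton non-degenerate $\mu$-constant deformations admit simultaneous embedded resolutions}, Compos. Math. 158 (2022).
\bibitem[McL20]{McL20} M. McLean, \emph{Floer cohomology and arc spaces}, lecture at the Symplectic Geometry Zoominar, June 2020.
\bibitem[Nak04]{Nak04} N. Nakayama, \emph{Zariski-decomposition and abundance}, MSJ Memoirs 14 (2004).
\bibitem[OAI26]{OAI26} OpenAI, \emph{Topological triviality of $\mu$-constant families of surface singularities}, preprint, github.com/openai/math (2026).
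\bibitem[Ped22]{Ped22} R. Pedrotti, \emph{Fixed point Floer cohomology of disjoint Dehn twists on a $w^+$-monotone manifold with rational symplectic form}, arXiv:2203.05979.
\bibitem[Tei77]{Tei77} B. Teissier, \emph{Vari\'et\'es polaires I. Invariants polaires des singularit\'es d'hypersurfaces}, Invent. Math. 40 (1977).
\bibitem[Tei80]{Tei80} B. Teissier, \emph{R\'esolution simultan\'ee I, II}, Lecture Notes in Math. 777, Springer (1980).
\bibitem[Var82]{Var82} A. N. Varchenko, \emph{The complex exponent of a singularity does not change along strata $\mu=\mathrm{const}$}, Funct. Anal. Appl. 16 (1982).
\bibitem[Wat80]{Wat80} K. Watanabe, \emph{On plurigenera of normal isolated singularities I}, Math. Ann. 250 (1980).
\end{thebibliography}
\end{document}
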